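\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{corollary}[theorem]{\sc Corollary}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\fl}[1]{\lfloor{#1}\rfloor}
\def\E{\mathbb E}\def\P{\mathbb P}\def\Z{\mathbb Z}\def\R{\mathbb R}
\def\bT{\mathbb T}\def\mE{\mathbf E}\def\ind{\mathbf 1}
\def\w{\omega}\def\e{\varepsilon}\def\ph{\varphi}\def\vs{\varsigma}
\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cH{\mathcal H}
\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cP{\mathcal P}
\def\cR{\mathcal R}\def\cW{\mathcal W}\def\cZ{\mathcal Z}
\DeclareMathOperator{\Var}{Var}
\allowdisplaybreaks[1]

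\begin{document}

\title[Particles in a conservative environment]
{Independent particles in a conservative\\ dynamical environment:\\
current fluctuations of order $t^{3/8}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{random walk on random walks, particle current, giant number
fluctuations, fractional Brownian motion, EW universality}
\subjclass[2020]{60K35, 60K37, 60F17}

\begin{abstract}
We consider independent particles on $\Z$ whose jump probabilities are read
from a Poisson system of independent random walks. Assuming that a single
particle is elliptic and ballistic, we construct stationary states and find
the scaling limit of their number and current fluctuations. The flux of the
particles is linear in their density, yet the limit is not the
Edwards--Wilkinson process known from i.i.d.\ environments. The number of
particles in an interval of length $L$ fluctuates on the scale $L^{3/4}$, and
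the current along the characteristic on the scale $t^{3/8}$. The limit solves
the stochastic heat equation with a noise of spatial covariance $|x|^{-1/2}$.
Its amplitude is an explicit multiple of the second derivative of the inverse
speed with respect to the density of the environment. For monotone nonconstant
jump probabilities with a drift of fixed sign, the amplitude is nonzero at all
densities outside a discrete set.
\end{abstract}
\maketitle

\section{Introduction and results}

Particles on $\Z$ jump independently of each other, with probabilities that
they read from a common environment. The environment evolves in time and does
not feel the particles. We ask how it changes the fluctuations of the particle
current.

The flux of independent particles is linear in their density. A one-dimensional
conservative system with linear flux is expected to lie in the
Edwards--Wilkinson (EW) class. In equilibrium, the number of particles in an
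interval of length $L$ should fluctuate on the scale $L^{1/2}$, and the current
across a characteristic on the scale $t^{1/4}$, with a fractional Brownian
limit. Without an environment this is proved in \cite{Se,Ku}. Joseph,
Rassoul-Agha and Sepp\"al\"ainen \cite{JRS} asked what an environment does to
this picture, and showed that it survives when the environment is i.i.d.\ in
space and time. They obtained the EW limit for the current centered at its
quenched mean and, for walks with two admissible steps, the order $t^{1/4}$ of
the quenched mean itself (see also \cite{BRS}). In a static environment the
quenched mean has Brownian fluctuations of order $t^{1/2}$ \cite{PS}.

Between these two cases lie environments that move, but relax slowly because
they carry a conserved quantity of their own. A standard example is a Poisson
system of independent random walks. For one particle in this environment, laws
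of large numbers, averaged central limit theorems and a sharp threshold for
ballisticity are known \cite{HHSST,HKT,CKR}. For the exclusion environment see
also \cite{HS,JM}. The introduction of \cite{CKR} describes even the search for
an invariant measure of the environment seen from the particle as beyond the
available methods. We know of no earlier limit theorem for the current of many
particles in such an environment.

We show that the EW picture fails here, and we identify what replaces it. In
the stationary state the number of particles fluctuates on the scale $L^{3/4}$.
The characteristic is displaced by an explicit Brownian term, as in \cite{PS}.
Along the displaced characteristic the current has order $t^{3/8}$ and
converges to a fractional Brownian motion with Hurst parameter $3/8$. There is
no weak coupling assumption.

The exponents have the following heuristic explanation. Let $\tau(\rho)$ be the
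mean time a particle needs per site when the environment has density $\rho$. A
density fluctuation $\delta\rho$ delays the particle by
$\tau'\delta\rho+\frac12\tau''(\delta\rho)^2$ per site. By the conservation
law, the linear term adds up to almost the same delay for all nearby particles.
The quadratic term is not conserved. Its correlation between two particles that
pass $a$ time units apart decays like $a^{-1/2}$, which is not integrable. The
idea that a squared EW slope acts as a correlated noise on a second field comes
from the physics literature on coupled interfaces \cite{EK}; see \cite{DBBR}
for coupled fields that travel at different speeds.

\subsection{The particle process and its invariant distributions}

Fix $q\in(0,1)$. Let $p_t(x)$ be the transition probability of the walk with
steps $-1,0,1$ taken with probabilities $q/2,1-q,q/2$. Let $\mu$ be the sum
over $x\in\Z$ of the laws of the two-sided trajectory $w=(w(t))_{t\in\Z}$ of
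this walk with $w(0)=x$. Under $\P=\P_\rho$ the environment $\w$ is a Poisson
process of trajectories with intensity $\rho\mu$. Its law is invariant under
the space-time shifts $\theta_{x,t}$. The occupation numbers and the centered
height function of the environment are
\begin{align*}
N(x,t)&=\w\{w:w(t)=x\},\\
h(x,t)&=\w\{w:w(0)\ge0,\,w(t)<x\}-\w\{w:w(0)<0,\,w(t)\ge x\}-\rho x .
\end{align*}
Thus $h(x,0)=\sum_{0\le y<x}(N(y,0)-\rho)$ for $x\ge0$. The word
\emph{trajectory} is reserved for the environment, and \emph{walk} or
\emph{particle} for what moves in it.

Fix $\kappa>0$ and a function $\pi:\Z_+\to[\kappa,1-\kappa]$. A walk at site
$x$ at time $t$ jumps to $x+1$ with probability $\pi(N(x,t))$, and otherwise to
$x-1$. The quenched law of the walk started at $(x,t)$ is $P^\w_{x,t}$, and the
averaged law is $P_{x,t}$. We omit the starting point when it is $(0,0)$. Our
standing assumption is ballisticity:
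\be\label{B}
\begin{array}{l}
\text{there are $u>0$ and a compact interval $I$ with $\rho$ in its interior
such that,}\\
\text{for each $k$, $P(X_t\le 2ut)=O(t^{-k})$ uniformly over densities in $I$.}
\end{array}
\ee
If $\inf\pi>1/2$, then \eqref{B} holds at every density by comparison with a
biased walk. Suppose instead that
\be\label{std}
\pi(0)=p_\circ,\qquad \pi(k)=p_\bullet\ \text{ for }k\ge1,\qquad
p_\bullet>\max(p_\circ,\tfrac12).
\ee
Theorem 1.5 of \cite{HHSST} states that for each $v_*<2p_\bullet-1$ there is
$c>0$ such that, at all sufficiently large densities,
$P(\exists t:X_t<v_*t-L)\le c^{-1}\exp(-c\log^{3/2}L)$ for all $L$. So
\eqref{B} holds at those densities.

\begin{theorem}\label{thm:inv}
Assume \eqref{B}.

{\rm(a)} The speed $v=v(\rho)=\lim X_t/t>0$ exists almost surely and is
infinitely differentiable in the interior of $I$. The limit
$D=\lim t^{-1}\Var\bigl(X_t-(v'/v)h(X_t,t)\bigr)$ exists and is positive.

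{\rm(b)} There is a unique $f\ge0$ with $\E f=1$ such that
$f(x,t)=f\circ\theta_{x,t}$ satisfies
\be\label{finv}
f(x,t+1)=\sum_y f(y,t)\,P^\w_{y,t}(X_{t+1}=x).
\ee
It is strictly positive, has moments of all orders, and is a function of
$\{N(\cdot,t):t<0\}$.
\end{theorem}

Fix $\lambda>0$. Given $\w$, let the initial occupation variables $\eta_0(x)$
be independent Poisson variables with means $\lambda f(x,0)$, and let the
particles move independently. By \eqref{finv} and Poisson thinning, as in
\cite{JRS}, the variables $\eta_t(x)$ are conditionally independent Poisson
with means $\lambda f(x,t)$. Hence $(N(\cdot,t),\eta_t)$ is a stationary Markov
process. Write $\tau(\rho)=1/v(\rho)$ and define
\be\label{K}
K=\frac{2\rho^2\,v^{7/2}\,\tau''(\rho)^2}{3D\sqrt{\pi q}} .
\ee
(Under a square root, $\pi$ always denotes the number.)

\begin{theorem}\label{thm:var}
Assume \eqref{B}. Then
\[
\lim_{L\to\infty}L^{-3/2}\Var\Bigl(\sum_{0\le x<L}f(x,0)\Bigr)=K,
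\qquad
\lim_{L\to\infty}L^{-3/2}\Var\Bigl(\sum_{0\le x<L}\eta_0(x)\Bigr)=\lambda^2K .
\]
\end{theorem}

When $K>0$ the stationary correlations are not summable, although the dynamics
is local. So this system with two conservation laws lacks the finite
susceptibility that nonlinear fluctuating hydrodynamics \cite{Sp} takes as its
input. The next theorem shows that $K>0$ is not an exceptional case.

\begin{theorem}\label{thm:K}
{\rm(a)} If $\inf\pi>1/2$, then $v$ is real analytic on $(0,\infty)$. If in
addition $\pi$ is monotone and not constant, then $K>0$ for all $\rho$ outside
a discrete subset of $(0,\infty)$.

{\rm(b)} In the case \eqref{std}, $K>0$ on an unbounded open set of densities.
\end{theorem}

\subsection{Limit of the current process}

In the stationary process, let $J(x,t)$ be the number of particles with $X_0<0$
and $X_t\ge x$, minus the number with $X_0\ge0$ and $X_t<x$. This is the net
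left-to-right current past an observer who travels from $(0,0)$ to $(x,t)$. For
$s\ge0$ and $r\in\R$ put
\begin{align*}
B_n(s)&=\frac{v'}{v}\,n^{-1/2}\,h(\fl{nvs},0),\\
Z_n(s,r)&=n^{-3/8}\Bigl\{\lambda^{-1}J\bigl(\fl{nvs+r\sqrt n},\fl{ns}\bigr)
-\sqrt n\,\bigl(B_n(s)-r\bigr)\Bigr\}.
\end{align*}

Let $B$ be a Brownian motion with variance $\rho(v')^2/v$ per unit time. Let
$Z$ be a continuous centered Gaussian process, independent of $B$, with
$Z(0,0)=0$ and
\be\label{Zcov}
\mE\bigl(Z(s,r)-Z(s',r')\bigr)^2
=K\,\mE\bigl|\,r-r'+\sqrt{D|s-s'|}\,\zeta\,\bigr|^{3/2},
\ee
where $\zeta$ is standard normal. This process is the solution with stationary
increments of
\[
Z_s=\tfrac D2Z_{rr}+\dot W,\qquad
\mE\,\dot W(s,r)\dot W(s',r')=\tfrac38KD\,\delta(s-s')\,|r-r'|^{-1/2}.
\]
Our main result is the following.

\begin{theorem}\label{thm:main}
Assume \eqref{B}. Under the averaged distribution,
\[
\bigl(B_n(s),\,Z_n(s,r)\bigr)\ \Longrightarrow\ \bigl(B(s),\,Z(s,r-B(s))\bigr)
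\]
in the topology of uniform convergence on compact subsets of $\R_+\times\R$.
The same holds with $J$ replaced by its quenched mean.
\end{theorem}

Setting $s=0$, and then $r=B_n(s)$, gives two fractional Brownian motions.

\begin{corollary}
Assume \eqref{B}.

{\rm(a)} The process $L^{-3/4}\sum_{0\le x<rL}(\eta_0(x)-\lambda)$, $r\ge0$,
converges to a fractional Brownian motion with Hurst parameter $3/4$ and
variance $\lambda^2Kr^{3/2}$.

{\rm(b)} The process $n^{-3/8}J(\fl{nvs+\sqrt nB_n(s)},\fl{ns})$, $s\ge0$,
converges to a fractional Brownian motion with Hurst parameter $3/8$ and
variance $\lambda^2K(Ds)^{3/4}\,\mE|\zeta|^{3/2}$.
\end{corollary}

We do not treat zero speed or the exclusion environment. At a density where
$\tau''=0$ the limit $Z$ vanishes, and we do not determine the true order of
the fluctuations there.

The proof uses the site $x$ as the evolution parameter and follows the times at
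which the particles arrive at $x$. Section \ref{sec:reg} collects facts about
one walk. Section \ref{sec:cov} contains the central estimate, which replaces
the quenched mean delay of a walk by a quadratic function of the environment.
It plays the role of the second order Boltzmann--Gibbs principle of \cite{GJ},
in a setting where the law of the environment seen from the walk is not
explicit. Section \ref{sec:inv} constructs $f$, Section \ref{sec:cur} proves
Theorems \ref{thm:var} and \ref{thm:main}, and Section \ref{sec:K} proves
Theorem \ref{thm:K}.

\subsection*{Further notational conventions}
Constants $C,c>0$ change from line to line. We write $\|\cdot\|_p$ for the
$L^p$ norm under the averaged law, and $O(y^{-\infty})$ for a quantity that is
$O(y^{-k})$ for every $k$. The time at which a walk first visits $x$ is $T_x$.
Times are absolute, so $T_x=t$ under $P^\w_{x,t}$. The $\sigma$-algebra
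generated by the entire trajectories that satisfy $w(t)<x$ is $\cF(x,t)$.
Increments of $h$ are compensated Poisson integrals, and therefore
\be\label{hmom}
\|h(x,t)-h(x',t')\|_p\le C_p\bigl(|x-x'|^{1/2}+|t-t'|^{1/4}\bigr).
\ee

Sections \ref{sec:cov}--\ref{sec:cur} have a large parameter $\ell$, whose
powers are rounded to integers when needed. For a deterministic $a$ we write
$Y\prec a$, or $Y=O_\prec(a)$, if $\|Y\|_p\le C_{p,\e}\ell^\e a$ for all
$p<\infty$ and $\e>0$, uniformly in all suppressed indices. This relation is
preserved by products, by conditional expectations, and by maxima over
polynomially many indices. We call $Y$ \emph{tame} if $Y\prec\ell^k$ for some
$k$, and \emph{negligible} if $Y\prec\ell^{-k}$ for all $k$. A tame variable
with a negligible $L^1$ norm is negligible. An event is \emph{very likely} if
its complement has negligible probability.

A tame variable is \emph{essentially $\cG$-measurable} if it differs negligibly
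from a $\cG$-measurable one. Such a factor can be taken out of
$E[\,\cdot\,|\cG]$ with a negligible error. We write $\cG'\sqsubset\cG$ if the
data that generate $\cG'$ agree with $\cG$-measurable data on a very likely
event. Then every tame $\cG'$-measurable variable is essentially
$\cG$-measurable. Testing against such variables shows that
$E[Y|\cG']-E[E[Y|\cG]\,|\cG']$ is negligible for tame $Y$. So conditional
estimates pass from $\cG$ to $\cG'$.

\section{Regeneration}\label{sec:reg}

The regeneration structure below, and the two-scale proof of its tail bound,
are due to Hil\'ario, den Hollander, dos Santos, Sidoravicius and Teixeira
\cite{HHSST}. We include proofs because we need a general $\pi$ and bounds that
are uniform over $I$, as all bounds in this section are.

Let $(U_t)_{t\in\Z}$ be i.i.d.\ uniform variables on $[0,1]$. The walk steps
right at time $t$ if $U_t\le\pi(N(X_t,t))$. In particular $U_t\le\kappa$ forces
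a step to the right. Put $\chi(x,t)=x-ut$, and for $z=(x,s)$ let
\begin{align*}
W^+_z&=\{w:\chi(w(t),t)\ge\chi(z)\text{ for some }t\ge s\},\\
W^-_z&=\{w:\chi(w(t),t)<\chi(z)\text{ for some }t\le s\}.
\end{align*}
Suppose $z'$ is not earlier than $z$ and $k=\chi(z')-\chi(z)\ge0$. Then
$W^-_z\subset W^-_{z'}$, $W^+_{z'}\subset W^+_z$, and
\be\label{cone}
\mu(W^-_z\cap W^+_{z'})\le Ce^{-ck}.
\ee
Indeed, given $w(s)=j$ the two conditions are independent, with probabilities
at most $Ce^{-c(j-x)^+}$ and $Ce^{-c(k+x-j)^+}$. Summing over $j$ gives
\eqref{cone}.

Call $s\ge1$ a \emph{regeneration time} if $z=(X_s,s)$ satisfies
\begin{itemize}
\item[(R1)] $\chi(X_t,t)<\chi(z)$ for $0\le t<s$,
\item[(R2)] $\chi(X_t,t)\ge\chi(z)$ for $t\ge s$,
\item[(R3)] $\w(W^-_z\cap W^+_z)=0$.
\end{itemize}
Let $\Omega_0$ be the event that (R2) and (R3) hold for $s=0$, and let
$\hat P=P(\,\cdot\,|\,\Omega_0)$. The event $\Omega_0$ is determined by
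$(U_t)_{t\ge0}$ and the trajectories in $W_0^+$.

\begin{lemma}\label{lm:reg}
{\rm(a)} With probability at least $c$, $\Omega_0$ occurs and $1$ is a
regeneration time.

{\rm(b)} The first regeneration time exceeds $y$ with probability
$O(y^{-\infty})$.

{\rm(c)} Let $\vs$ be the first regeneration time with $X_\vs\ge x$, and let
$z=(X_\vs,\vs)$. Let $\cP$ be generated by $z$, $(U_t)_{t<\vs}$ and the
trajectories outside $W_z^+$. After a shift of $z$ to the origin,
$(U_t)_{t\ge\vs}$ and the trajectories in $W_z^+$ are independent of $\cP$ and
distributed as under $\hat P$.
\end{lemma}

\begin{proof}
(a) By \eqref{cone}, (R3) holds at both $(0,0)$ and $(1,1)$ with probability at
least some $c_0>0$. By \eqref{B}, for a large fixed $m$ the walk from $(m,m)$
enters $\{\chi<1\}$ with probability at most $c_0/2$. Independently of these
events, the first $m$ steps are forced with probability $\kappa^m$.

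(b) Let $R=\lceil\e\log y\rceil$ with $\e$ so small that
$\kappa^R\ge cy^{-1/4}$. Let $m=\lceil y^{\e'}\rceil$ with $\e'<1/4$ so small
that $m^4\mu(W_0^-\cap W^+_{(R,R)})\to0$. Let $t_j$ be the first time when
$\chi(X_t,t)\ge jm$, and put $z_j=(X_{t_j},t_j)$ and $\hat z_j=z_j+(R,R)$. Let
$\cP_j$ be generated by $z_j$, $(U_t)_{t<t_j}$ and the trajectories in
$W^-_{z_j}$. The event $z_j=z$ involves only trajectories in $W^-_z$. So, given
$\cP_j$, the remaining trajectories form a Poisson process on the complement of
$W^-_{z_j}$.

Let $E_j$ be the event that the $R$ steps after $t_j$ are forced, and that
$\hat z_j$ satisfies (R3), and (R2) up to time $t_{j+1}$. Then
$E_j\in\cP_{j+1}$. The condition
\be\label{clean}
\w(W^-_{z_j}\cap W^+_{\hat z_j})=0
\ee
is $\cP_j$-measurable and is part of (R3) at $\hat z_j$. When it holds,
$P(E_j|\cP_j)\ge\kappa^RP(\Omega_0)$.

Let $F_j\in\cP_j$ be the event that $t_j-t_{j-1}>m^2$ or
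$\w(W^-_{z_{j-1}}\cap W^+_{\hat z_j})>0$. Suppose \eqref{clean} fails and $F_j$
does not occur. Then a trajectory outside $W^-_{z_{j-1}}$ lies in
$W^-_z\cap W^+_{z+(R,R)}$ for one of $O(m^4)$ points $z$ determined by
$z_{j-1}$. Given $\cP_{j-1}$ this has probability at most $1/2$ for large $y$.
Therefore $P(E_j\cup F_j|\cP_{j-1})\ge cy^{-1/4}$. Using even $j$, we see that
some $E_j\cup F_j$ with $j\le\sqrt y$ occurs with probability
$1-O(y^{-\infty})$.

By \eqref{B}, \eqref{cone} and a union bound, the following also hold with
probability $1-O(y^{-\infty})$. We have $t_j\le y$ for $j\le\sqrt y+1$. Every
walk started in $[-y,y]\times[0,y]$ increases $\chi$ by $m$ within time $m^2$
and never decreases it by $m/2$. No $F_j$ with $j\le\sqrt y$ occurs. On this
event $E_j$ implies that $t_j+R\le y$ is a regeneration time.

(c) Fix $z=(x',s)$. On $\theta_z^{-1}\Omega_0$ no trajectory of $W_z^+$ visits
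$\{\chi<\chi(z)\}$ up to time $s$. If moreover the walk reaches $z$ and (R1)
holds there, then for an earlier candidate $z'$ condition (R2) needs checking
only up to time $s$, and (R3) involves only $W^-_{z'}\subset W^-_z$. So
$\{(X_\vs,\vs)=z\}$ is the intersection of $\theta_z^{-1}\Omega_0$ with an
event determined by $(U_t)_{t<s}$ and the trajectories outside $W^+_z$. The
claim follows from the independence of a Poisson process on disjoint sets.
\end{proof}

Define
\[
V_x=\bigl(T_{x+1}-T_x,\ h(x+1,T_{x+1})-h(x,T_x)\bigr).
\]
A trajectory contributes to $h(x',t')-h(x,t)$ only if it is strictly to the left
of one of the two points and weakly to the right of the other. So in Lemma
\ref{lm:reg}(c), $V_y$ is $\cP$-measurable for $y<X_\vs$, and is a function of
the shifted data for $y\ge X_\vs$. Hence $(V_x)$ is a delayed regenerative
sequence. Its cycle lengths, and the sums of $|V_x|$ over a cycle, have moments
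of all orders. A cycle consists of one step with probability at least $c$.

In particular $X_t/t\to v\in[2u,1-2\kappa]$. The stationary version $(V^*_x)$
has correlations $O(x^{-\infty})$. Its mean is $(\tau,0)$ by the law of large
numbers and \eqref{hmom}. Rosenthal's inequality gives
\be\label{Vmom}
\Bigl\|\sum_{x\le i<y}\bigl(V_i-(\tau,0)\bigr)\Bigr\|_p\le C_p\sqrt{y-x},
\qquad \|X_t-vt\|_p\le C_p\sqrt t .
\ee

We use the renewal theorem in its coupling form \cite{Li}. Suppose the gaps of
a renewal sequence have bounded moments of all orders and equal $1$ with
probability at least $c$. Then the sequence can be coupled with its stationary
version at a common renewal whose moments are bounded in terms of these data.
If the gaps have an exponential moment, so does the coupling time.

\begin{lemma}\label{lm:mix}
Let $\cG_x$ be generated by $\cF(x,0)$ and $(U_t)_{0\le t<T_x}$. The total
variation distance between the conditional law of $(V_{y+i})_{i\ge0}$ given
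$\cG_{\fl{y/2}}$ and the law of $(V^*_i)_{i\ge0}$ has mean $O(y^{-\infty})$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lm:reg}(c) with $x=2y/3$. With probability $1-O(y^{-\infty})$
we have $X_\vs\le3y/4$ and $\vs\le y/u$, and no trajectory with $w(0)<y/2$ lies
in $W^+_z$. On this event the data generating $\cG_{\fl{y/2}}$ agree with
$\cP$-measurable data. Given $\cP$, the renewal coupling succeeds before level
$y$ with probability $1-O(y^{-\infty})$.
\end{proof}

\begin{lemma}\label{lm:smooth}
The function $\tau$ is infinitely differentiable in the interior of $I$.
\end{lemma}

\begin{proof}
Let $\tau_y(\rho)=E[T_{y+1}-T_y;\,T_{y+1}\le y/u]$. By Lemma \ref{lm:mix},
$\tau_y-\tau=O(y^{-\infty})$ uniformly on $I$. The integrand is at most $y/u$
and depends on a set of trajectories of $\mu$-measure $O(y)$. So the $k$th
derivative of $\tau_y$ is $O(y^{k+1})$. By interpolation between orders $0$ and
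$2k$, the $k$th derivative of $\tau_{y+1}-\tau_y$ is $O(y^{-\infty})$, which is
summable.
\end{proof}

From now on $\tau,\tau',\tau''$ are evaluated at the fixed density $\rho$. The
basic coordinate is the arrival time corrected for the linear effect of the
environment:
\be\label{S}
S(x,t)=t-\tau x-\tau'h(x,t),\qquad S_x=S(x,T_x),\qquad \xi_x=S_{x+1}-S_x .
\ee
Let $\sigma^2$ be the sum of the covariances of the stationary version of
$(\xi_x)$. Since $X_t-vt-(v'/v)h(X_t,t)=-vS(X_t,t)$, the regenerative structure
shows that the limit $D$ exists and
\be\label{Dsig}
D=v^3\sigma^2 .
\ee
This proves Theorem \ref{thm:inv}(a), except for $\sigma>0$, which follows from
Lemma \ref{lm:one} below.

\section{Covariances of quenched means}\label{sec:cov}

Fix the scales
\[
b=\ell^{0.6},\qquad d=\ell^{0.55},\qquad d_1=\ell^{0.16}.
\]
We consider walks started at $(0,s)$ with $|s|\le\ell^{1.01}$, and set
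\[
\Delta^-=S_d-S_0,\qquad\Delta=S_{b+d}-S_d,\qquad G(s)=E^\w_{0,s}\Delta,\qquad
\cF_0=\cF(d/16,0).
\]
The gap $d$ is much longer than the distance a trajectory travels in time
$\ell^{1.01}$.

\begin{lemma}\label{lm:loc}
Suppose $x'-x\ge\ell^c(1+|t-t'|)^{1/2}$ for a fixed $c>0$, and all coordinates
are polynomially bounded in $\ell$. Then $\cF(x,t)\sqsubset\cF(x',t')$.
Moreover, let $Y$ be a tame function of the path up to time $T_x$ of a walk
started to the left of $x$, and of the increments of $h$ along this path. Then
$E^\w[Y;\,T_x=t]$ is essentially $\cF(x',t')$-measurable.
\end{lemma}

\begin{proof}
By Gaussian bounds, $\mu\{w(t)<x,\,w(t')\ge x'\}$ is negligible. This is the
first claim. By \eqref{Vmom}, very likely $T_x-T_y\le2\tau(x-y)+\ell^c$ for all
$y$ between the starting site and $x$. If also $T_x=t$, the path stays in
\be\label{wedge}
\{(y,s):y\le x,\ 0\le t-s\le2\tau(x-y)+\ell^c\}.
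\ee
The contribution of such paths depends only on the trajectories that visit this
region. Those among them with $w(t')\ge x'$ have negligible $\mu$-measure.
\end{proof}

\begin{lemma}\label{lm:one}
{\rm(a)} $E_{0,s}[\Delta|\cF_0]$ is negligible, and
\[
E_{0,s}\bigl[(\Delta^-+\Delta)^2-(\Delta^-)^2\,\big|\,\cF_0\bigr]
=\sigma^2b+O_\prec(1).
\]

{\rm(b)} Very likely $\E[\Var^\w_{0,s}(\Delta)\,|\,\cF_0]\ge cb$.
\end{lemma}

\begin{proof}
Since $\cF_0\sqsubset\cF(d/8,s)$, we may take $s=0$ and condition on
$\cF=\cF(d/8,0)$.

(a) The first claim follows from Lemma \ref{lm:mix}. The second expression is
the sum of the conditional means of $\xi_x\xi_y$ over $x,y\ge0$ with
$d\le x\vee y<b+d$. If $x\wedge y\ge d/4$, Lemma \ref{lm:mix} replaces the term
by the stationary covariance, and these covariances sum to $\sigma^2b+O(1)$. If
$x<d/4$, then $\xi_x$ is essentially $\cG_{d/2}$-measurable while
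$E[\xi_y|\cG_{d/2}]$ is negligible.

(b) Let $n=b+d$. By \eqref{hmom} and \eqref{Vmom},
$h(n,T_n)-h(n,\fl{\tau n})\prec b^{1/8}$. So $\Delta-T_n$ is a function of $\w$
plus $O_\prec(\sqrt d)$, and it suffices to treat $T_n$.

Fix an integer $m$. Let $T^{(j)}_n$ be the hitting time when the steps at times
in $[jm,jm+m)$ are forced. Two walks of the same parity driven by the same
$U_t$ cannot cross, so $T_n^{(j)}\le T_n$. The events that these blocks of
steps are forced are independent under $P^\w$. The inequalities of Bessel and
Jensen give
\be\label{bessel}
\E[\Var^\w(T_n)|\cF]\ge\kappa^m\sum_j\bigl(E[T_n-T_n^{(j)}|\cF]\bigr)^2 .
\ee

We claim that, for a large fixed $m$,
\be\label{gain}
\hat E[T_k-T^{(0)}_k]\ge1\qquad\text{for all }k\ge m .
\ee
The renewal theorem gives $\hat ET_k=\tau k+O(1)$. Next, $T^{(0)}_k-m$ is the
sum of the first $k-m$ crossing times $V'_y$ of the walk from $(m,m)$.
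Approximate $\Omega_0$ by checking (R2) only up to time $y/4$, and (R3) only
for trajectories with $w(m)<m+\fl{y/2}$. The error has probability
$O(y^{-\infty})$, uniformly in $m$. For $y\ge2$ the approximating event is
determined by $(U_t)_{t<m}$ and by the $\sigma$-algebra $\cG_{\fl{y/2}}$ of the
walk from $(m,m)$. So Lemma \ref{lm:mix} gives
$\hat EV'_y=\tau+O((1+y)^{-\infty})$, uniformly in $m$. Thus the left side of
\eqref{gain} is $(\tau-1)m+O(1)$. Since $\tau>1$, \eqref{gain} follows.

Now let $n/4\le jm\le n/2$. Restrict the nonnegative variable $T_n-T_n^{(j)}$
to the event that $jm$ is a regeneration time. On this event both walks satisfy
(R2) at time $jm$, so by \eqref{gain} the conditional mean of the difference
given the past is at least $1$. Let $\cP$ be as in Lemma \ref{lm:reg}(c) with
$x=d/4$. Then $\cF\sqsubset\cP$, and by the renewal theorem, very likely
$P(jm\text{ is a regeneration time}\,|\cP)\ge c$. So very likely each of these
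terms in \eqref{bessel} is at least $c$.
\end{proof}

The quadratic function of the environment that drives the fluctuations is
\[
Q(x,t)=(N(x,t)-\rho)^2-N(x,t).
\]
It is the double Wiener--It\^o integral $I_2(e\otimes e)$ of
$e=\ind\{w(t)=x\}$. Its mean at density $\rho'$ is $(\rho'-\rho)^2$, and
$\E\,Q(x,t)Q(x',t')=2\rho^2p_{|t-t'|}(x-x')^2$. For $d\le x<b+d$ put
\[
Q_x(s)=Q(x+d_1,s+\fl{\tau x}),\qquad
R_x(s)=E^\w_{0,s}\xi_x-\tfrac12\tau''Q_x(s).
\]
Let $R(s)$ be the sum of all $R_x(s)$. Let $\hat Q(s)$ be the sum of $Q_x(s)$
over $x<b-d$, and $\check Q(s)$ the sum over $x\ge b-d$. Then
\be\label{Gsplit}
G=R+\tfrac12\tau''(\hat Q+\check Q).
\ee
Up to negligible errors, the $Q_x(s)$ with $x$ in one residue class modulo
$\ell^\e$ are functions of disjoint sets of trajectories. With \eqref{Vmom}
this gives $G,R,\hat Q,\check Q\prec\sqrt b$. Also, $\hat Q$ and $\check Q$ are
independent of $\cF_0$ up to negligible errors.

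We use the local limit theorem in the following form
\cite[Theorem 2.3.11]{LL}: for $|x|\le ct$,
\be\label{lclt}
p_t(x)=\frac{e^{-x^2/2qt}}{\sqrt{2\pi qt}}\,
\exp\bigl\{O(t^{-1/2}+|x|^3t^{-2})\bigr\}.
\ee
Let $a=|s-s'|$. Summing $p^2$ over $x-x'$ gives
\be\label{Qcov}
0\le\E\,\hat Q(s)\hat Q(s')\le\frac{Cb}{\sqrt{1+a}},\qquad
0\le\E\,\check Q(s)\check Q(s')\le\frac{Cd}{\sqrt{1+a}} .
\ee
If $\ell^{0.9}\le a\le2\ell^{1.01}$, only the $x$ within $\ell^{0.51}$ of an
end of the range feel the truncation of this sum, and
\be\label{Qasym}
\E\,\hat Q(s)\hat Q(s')=\frac{2\rho^2(b-2d)}{\sqrt{4\pi qa}}
\bigl(1+O(\ell^{-0.09})\bigr).
\ee
The remainder $R$ decorrelates faster.

\begin{proposition}\label{prop:BG}
If $|s|,|s'|\le\ell^{1.01}$ and $a=|s-s'|\ge\ell^{0.4}$, then
\[
\E[R(s)R(s')\,|\,\cF_0]\prec b\,a^{-2/3}.
\]
\end{proposition}

The proposition rests on an estimate for a single term.

\begin{lemma}\label{lm:step}
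Let $\ell^{0.4}\le a\le2\ell^{1.01}$, $a/4\le|t_*-\tau x|\le a$ and
$0\le y\le x-a^{0.51}$. Let $\cK=\cF(y,t_*)$, let $\cN$ be generated by
$N(\cdot,t_*)$, and let $\bar R=\E[R_x(0)|\cK\vee\cN]$. Then $\E[R_x(0)|\cK]$
is negligible and $\E[\bar R^2|\cK]\prec a^{-6/5}$.
\end{lemma}

\begin{proof}
{\it Step 1: reduction to a window.} Let $\delta$ be an even integer of size
$\ell^{0.01}$. By the Markov property $R_x(0)=\sum_s\beta(s)R^s$, where
\[
\beta(s)=P^\w(T_{x-\delta}=s),\qquad
R^s=E^\w_{x-\delta,s}\xi_x-\tfrac12\tau''Q_x(0).
\]
The terms with $|s-\tau x|>\ell^{0.31}$ have a negligible sum. For the others
let $\cH=\cH_s=\cF(x-\delta/2,s)$. By Lemma \ref{lm:loc}, $\cK\sqsubset\cH$ and
$\beta(s)$ is essentially $\cH$-measurable. With
$\bar R^s=\E[R^s|\cH\vee\cN]$, we shall prove that
\be\label{goal}
\E[R^s|\cH]\text{ is negligible}\qquad\text{and}\qquad
\E[(\bar R^s)^2|\cH]\prec a^{-6/5}.
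\ee
The first statement gives the first claim. For the second claim, use
$\sum\beta(s)\le1$ to write, up to negligible errors,
\[
\E[\bar R^2|\cK]=\sum_s\E[\beta(s)\bar R^s\bar R\,|\cK]
\le\tfrac12\E[\bar R^2|\cK]
+\tfrac12\E\Bigl[\sum_s\beta(s)\,\E[(\bar R^s)^2|\cH_s]\,\Big|\,\cK\Bigr].
\]
So \eqref{goal} implies the lemma.

\smallskip
{\it Step 2: the smoothing operator.} Given $\cH$, the other trajectories form
a Poisson process $\w'$ on $H=\{w:w(s)\ge x-\delta/2\}$. A square integrable
function of $\w'$ has a chaos expansion $\sum_nI_n(g_n)/n!$, and its second
moment is $\sum_n\rho^n\|g_n\|^2/n!$. For a function of polynomial growth of
the trajectories in a set of finite measure, $\int g_n\,d\mu^n$ is the $n$th
derivative of the mean with respect to the density
\cite[Chapters 18--19]{LP}. Given their positions at time $t_*$, the
trajectories of $\w'$ are independent. Hence conditioning on $\cN$ replaces
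$g_n$ by $\Pi^{\otimes n}g_n$, where $\Pi$ is the orthogonal projection of
$L^2(H,\mu)$ onto the functions of $w(t_*)$:
\[
\Pi g(j)=\frac1{m(j)}\int g(w)\ind\{w(t_*)=j\}\,d\mu,\qquad
m(j)=\sum_{i\ge x-\delta/2}p_{|t_*-s|}(j-i).
\]

Let $1\le k\le2d_1$. Suppose $g$ depends only on the piece of $w$ in a time
interval that contains $s$ and has length at most $k^2$. Suppose also that $g$
vanishes unless both ends of this piece are within distance $k$ of $x$. We
claim that there is $\psi$, not depending on $g$, such that
\be\label{Pi}
\|\psi\|_2^2\prec a^{-1/2},\qquad
\Bigl\|\Pi g-\psi\int g\,d\mu\Bigr\|_2^2\prec
k^2a^{-3/2}\|g\|_1^2+\ell^{-100}\|g\|_2^2 ,
\ee
with norms taken with respect to $\mu$.

To see this, let $t'$ be the end of the time interval closer to $t_*$. By the
Markov property of $\mu$, the integral in $\Pi g(j)$ equals
$\int g(w)p_{|t_*-t'|}(j-w(t'))\,d\mu$. Abbreviate
$\bar p(j)=p_{|t_*-s|}(j-x)$. For $|j-x|\le\ell^\e\sqrt a$, \eqref{lclt} gives
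\[
p_{|t_*-t'|}(j-w(t'))=\bar p(j)\bigl(1+O(\ell^{3\e}k/\sqrt a)\bigr),\qquad
m(j)\ge c\,\ell^{-\e}\sqrt a\,\bar p(j).
\]
The second bound comes from the terms with $x\le i\le x+\ell^{-\e}\sqrt a$.
Take $\psi=\bar p/m$ for $|j-x|\le\sqrt a\log\ell$, and $\psi=0$ elsewhere.
Then $\|\psi\|_2^2=\sum\bar p^2/m\prec a^{-1/2}$, and these $j$ give the first
error term in \eqref{Pi}. By the Cauchy--Schwarz inequality, the other $j$
contribute at most $\int g^2\ind\{|w(t_*)-x|>\sqrt a\log\ell\}\,d\mu$, which is
a negligible multiple of $\|g\|_2^2$. This proves \eqref{Pi}.

\smallskip
{\it Step 3: three coefficients vanish.} Up to a negligible error,
$R^s=R'+\frac12\tau''R''$, where
\[
R'=E^\w_{x-\delta,s}[\xi_x;\,T_{x+1}\le s+\delta^2]-\tfrac12\tau''Q(x,s),
\qquad R''=Q(x,s)-Q_x(0).
\]
We have $R'\prec1$. It depends only on the pieces during $[s,s+\delta^2]$ of
the trajectories in $\cW=\{w:|w(s)-x|\le3\delta^2\}$.

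Let $F(\rho')$ be the mean of $R'$ when $\cH$ is frozen and $\w'$ is given
density $\rho'$. The function $h$ remains centered at $\rho$, so its stationary
increments at density $\rho'$ have mean $\rho'-\rho$. By Lemma \ref{lm:mix} at
density $\rho'$, the difference between $F(\rho')$ and
\be\label{taylor}
\tau(\rho')-\tau-\tau'\cdot(\rho'-\rho)-\tfrac12\tau''\cdot(\rho'-\rho)^2
\ee
is negligible under $\P_{\rho'}$. If $|\rho'-\rho|\le1/\delta$, the density of
$\P_\rho$ with respect to $\P_{\rho'}$, restricted to $\cW$, is bounded in
$L^2$. So the difference is also negligible under $\P_\rho$, uniformly in such
$\rho'$. The third derivative of $F$ is tame. By Lemma \ref{lm:smooth},
\eqref{taylor} is $O(|\rho'-\rho|^3)$. Finite differences with step
$\ell^{-k}$, for arbitrarily large $k$, now show that $F(\rho)$, $F'(\rho)$ and
$F''(\rho)$ are negligible. Thus the chaos kernels of $R'$ satisfy
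\be\label{vanish}
\int g_n\,d\mu^n\ \text{ is negligible for }n=0,1,2 .
\ee

\smallskip
{\it Step 4: conclusion.} Restrict $\Pi$ to the functions on $H\cap\cW$ of the
piece during $[s,s+\delta^2]$. Let $\Pi_0$ be the projection onto the constants
in this space. By \eqref{Pi} with $k=4\delta^2$,
\[
\|\Pi\|^2\prec\delta^2a^{-1/2},\qquad
\|\Pi(1-\Pi_0)\|^2\prec\delta^6a^{-3/2}.
\]
For $n=1,2$, the part $\Pi_0^{\otimes n}g_n$ is negligible by \eqref{vanish},
and $\|\Pi^{\otimes n}(1-\Pi_0^{\otimes n})\|\le2\|\Pi(1-\Pi_0)\|$. For $n\ge3$
we have $\|\Pi^{\otimes n}\|\le\|\Pi\|^3$. So the contribution of $R'$ to the
second moment in \eqref{goal} is $O_\prec(\delta^6a^{-3/2})$.

Up to a negligible error, $R''=I_2(e\otimes e-e'\otimes e')$ with
\[
e=\ind\{w(s)=x\},\qquad
e'=\ind\{w(\fl{\tau x})=x+d_1,\ |w(s)-x-d_1|\le d_1/2\}.
\]
Here we used $|s-\tau x|\le\ell^{0.31}\ll d_1^2$. Both functions are supported
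in $H$, and their integrals equal $1$ up to a negligible error. By \eqref{Pi},
$\|\Pi e\|^2+\|\Pi e'\|^2\prec a^{-1/2}$ and
$\|\Pi(e-e')\|^2\prec d_1^2a^{-3/2}$. So $R''$ contributes
$O_\prec(d_1^2a^{-2})$. Since $a\ge\ell^{0.4}$, both contributions are
$O_\prec(a^{-6/5})$. The first part of \eqref{goal} follows from \eqref{vanish}
with $n=0$, because a double integral has mean zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:BG}]
We estimate $\E[R_x(s)R_{x'}(s')|\cF_0]$. In both cases below
$t_*=s+\fl{\tau x+a/2}$, and $\cF_0\sqsubset\cK$.

Suppose first that $|x-x'|>4a^{0.51}$. By symmetry let $x>x'$. Take
$\cK=\cF(x-\lceil a^{0.51}\rceil,t_*)$. By Lemma \ref{lm:loc}, $R_{x'}(s')$ is
essentially $\cK$-measurable. By Lemma \ref{lm:step}, shifted in time,
$\E[R_x(s)|\cK]$ is negligible. So the term is negligible.

Suppose next that $|x-x'|\le4a^{0.51}$. By symmetry let $s<s'$. Take
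$\cK=\cF(x\wedge x'-\lceil a^{0.51}\rceil,t_*)$. Hitting times deviate from
their linear approximation by $O_\prec(\ell^{0.3})$, which is much less than
$a$. So up to a negligible error, $R_x(s)$ is a function of the parts of the
trajectories before time $t_*$.

The second walk either starts after time $t_*$, or very likely has not reached
$x'-va/4$ by that time. In the latter case Lemma \ref{lm:loc} shows that the
quenched law of its position at time $t_*$ is essentially $\cK$-measurable. So
up to a negligible error, $R_{x'}(s')$ is a function of $\cK$ and of the parts
of the trajectories after $t_*$.

Given $\cK\vee\cN$, the collection of earlier parts and the collection of later
parts are independent. By the Cauchy--Schwarz inequality and Lemma
\ref{lm:step}, applied to each walk, $\E[R_x(s)R_{x'}(s')|\cK]\prec a^{-6/5}$.
There are $O(ba^{0.51})$ such pairs, and $0.51-6/5<-2/3$.
\end{proof}

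\section{Invariant measures}\label{sec:inv}

\subsection{Expansion in blocks}
Let $x_k=kb$, $t_k=\fl{\tau x_k}$ and $\bT_k=\{t:|t-t_k|\le\ell^{1.01}\}$. Let
$\cF_k$ be generated by the trajectories in
\[
H_k=\bigcup_{0\le j\le k}\{w:w(t_j)<x_j+d/16\}.
\]
For $t\in\bT_k$ write $G_k(t)=G(t-t_k)\circ\theta_{x_k,t_k}$, and define
$R_k,\hat Q_k,\check Q_k$ in the same way. By Lemma \ref{lm:loc} these
variables are essentially $\cF_{k+2}$-measurable, while $S(x_k,t)$ and
$P^\w_{0,s}(T_{x_k}=t)$ are essentially $\cF_k$-measurable. Since
$\cF_k\sqsubset\cF(x_k+d/16,t_k)$, the estimates of Section \ref{sec:cov} apply
to block $k$ given $\cF_k$.

For martingale differences, Burkholder's inequality \cite[Theorem 21.1]{Bu}
states that
\be\label{burk}
\Bigl\|\sum M_k\Bigr\|_p\le C_p\Bigl\|\sum\E[M_k^2|\cF_k]\Bigr\|_{p/2}^{1/2}
+C_p\bigl\|\max|M_k|\,\bigr\|_p,\qquad p\ge2 .
\ee
It remains true, up to a negligible error, for polynomially many tame $M_k$
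that are essentially $\cF_{k+2}$-measurable and have negligible
$\E[M_k|\cF_k]$. To see this, treat even and odd $k$ separately.

A \emph{test function} is a deterministic $\ph(x,y)$ on $[0,m]\times\R$, with
$m\le C\ell^2$, such that
\be\label{test}
\partial_x\ph+\tfrac12\sigma^2\partial_y^2\ph=0,\qquad
|\partial_y^i\ph|\le C_i\ell^{-i}\quad(i\ge0).
\ee
Primes on $\ph$ denote derivatives in $y$. Sums over $k$ run over
$0\le k<\fl{m/b}$, and sums over $t$ within block $k$ run over $\bT_k$.

\begin{lemma}\label{lm:exp}
For $|s|\le\ell^{1.005}$ and $\beta_k(t)=P^\w_{0,s}(T_{x_k}=t)$,
\[
E^\w_{0,s}\ph(m,S_m)-\ph(0,S(0,s))
=\sum_k\sum_t\beta_k(t)\,\ph'(x_k,S(x_k,t))\,G_k(t)+O_\prec(\ell^{-0.6}).
\]
\end{lemma}

\begin{proof}
Let $\Delta_k^-$ and $\Delta_k$ be the increments of $S_x$ from $x_k$ to
$x_k+d$, and from $x_k+d$ to $x_{k+1}+d$. By Taylor's formula, \eqref{test} and
\eqref{Vmom},
\begin{multline*}
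\ph(x_{k+1},S_{x_{k+1}+d})-\ph(x_k,S_{x_k+d})\\
=\ph'\Delta_k+\tfrac12\ph''\bigl[(\Delta_k^-+\Delta_k)^2-(\Delta^-_k)^2
-\sigma^2b\bigr]+O_\prec(b^{3/2}\ell^{-3}),
\end{multline*}
with the derivatives evaluated at $(x_k,S_{x_k})$. Sum over the $O(\ell^2/b)$
blocks and take the quenched mean. Very likely $T_{x_k}\in\bT_k$ for all $k$.
The first order terms give the sum in the statement. The remainders and the two
ends contribute $O_\prec(\sqrt b/\ell)$. Each second order term is
$O_\prec(b\ell^{-2})$, and by Lemma \ref{lm:one}(a) its conditional mean given
$\cF_k$ is $O_\prec(\ell^{-2})$. By \eqref{burk}, their sum is
$O_\prec(\sqrt b/\ell+1/b)$.
\end{proof}

The next estimate is not sharp, but it needs no information about the invariant
density. As in \cite{BS,JRS}, it comes from bounding the time that two walks in
the same environment spend close together.

\begin{proposition}\label{prop:crude}
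For every test function, $E^\w\ph(m,S_m)-\ph(0,0)\prec\ell^{-0.1}$.
\end{proposition}

\begin{proof}
Let $a_0=\ell^{0.4}$ and
$\Lambda_k=\sum_{|t-t'|<a_0}\beta_k(t)\beta_k(t')$. Insert \eqref{Gsplit} in
Lemma \ref{lm:exp} and apply \eqref{burk} to each of the three sums. The $k$th
term is $O_\prec(\sqrt b/\ell)$. By \eqref{Qcov} and Proposition \ref{prop:BG},
its conditional variance is at most
$O_\prec(b\ell^{-2})(\Lambda_k+a_0^{-1/2})$. So it suffices to prove
\be\label{loctime}
\sum_k\Lambda_k\prec\ell a_0/b .
\ee

Run two walks independently in the same environment, and let $Y_x=S_x-S'_x$.
The function $g(y)=(a_0^2+y^2)^{1/2}$ satisfies $|g'|\le1$, $g''>0$ and
$|g'''|\le Cg''/a_0$. Since $\sqrt b\ll a_0$, up to a negligible error,
\begin{multline*}
g(Y_{x_{k+1}+d})-g(Y_{x_k+d})=g'(Y_{x_k})(\Delta_k-\Delta_k')\\
+\tfrac12g''(Y_{x_k})\bigl[(\Delta_k-\Delta_k')^2
+O_\prec(\sqrt{bd}+b^{3/2}/a_0)\bigr].
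\end{multline*}
Take the quenched mean, decompose according to the two hitting times of $x_k$,
and condition on $\cF_k$. The first term becomes negligible by Lemma
\ref{lm:one}(a). Given the two hitting times, the quenched mean of
$(\Delta_k-\Delta'_k)^2$ is at least the quenched variance of $\Delta_k$. So by
Lemma \ref{lm:one}(b), the second term becomes at least
$cb\,E^\w g''(Y_{x_k})$, up to a negligible error.

If the two hitting times differ by less than $a_0$, then very likely
$|Y_{x_k}|\le2a_0$ by \eqref{hmom}, and so $g''(Y_{x_k})\ge c/a_0$. Summed over
$k\ge j$, the increments of $g$ telescope to $O_\prec(\ell)$. Hence
\[
\Lambda^*=\max_j\ \E\Bigl[\sum_{k\ge j}\Lambda_k\,\Big|\,\cF_j\Bigr]
\prec\ell a_0/b .
\]
We may replace $\Lambda_k$ by $\E[\Lambda_k|\cF_k]$. Let
$\Lambda=\sum\Lambda_k$. Stopping at the first partial sum that exceeds $y$
gives $\E(\Lambda-y)^+\le\E[\Lambda^*;\Lambda>y]$. Integration against
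$y^{p-2}dy$ gives $\|\Lambda\|_p\le p\|\Lambda^*\|_p$ (this is the
Garsia--Neveu lemma). So \eqref{loctime} holds.
\end{proof}

\subsection{The stationary arrival rate}
Let $\gamma_x$ and $\Phi_x$ be the density and the distribution function of the
centered normal law with variance $\sigma^2x$. We pass from Proposition
\ref{prop:crude} to a pointwise bound by descending through scales. A related
strategy is used for static environments in \cite{BCR}.

\begin{proposition}\label{prop:nu}
There is a function $\nu\ge0$ of $\{N(\cdot,t):t<0\}$, with mean $1$ and
moments of all orders, such that $\nu_x(t)=\nu\circ\theta_{x,t}$ satisfies
\be\label{nuinv}
\nu_{x'}(t)=\sum_s\nu_x(s)P^\w_{x,s}(T_{x'}=t),\qquad x<x' .
\ee
It is essentially $\cF(\ell^{0.51},0)$-measurable,
$\E[\nu\,E^\w T_1]=\tau$, and
\be\label{disc}
\Bigl\|\sum_{t=1}^m(\nu_0(t)-1)\Bigr\|_p\le C_p\,m^{0.92}.
\ee
\end{proposition}

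\begin{proof}
For $x\ge-L$ let $\nu^L_x(t)=\sum_sP^\w_{-L,s}(T_x=t)$. If $F$ is an event for
the walk and the environment that is invariant under simultaneous time shifts,
then
\be\label{mtp}
\E\sum_sP^\w_{-L,s}(T_x=t,\,F)=P_{-L,0}(F).
\ee
In particular $\E\nu_x^L(t)=1$. All estimates below are uniform in $L$.

Fix a large $\ell_0$. For $-L\le x\le0$ let $\ell(x)=(\ell_0^2-x)^{1/2}$ and
\[
\Gamma_x(y)=\sum_t\nu^L_x(t)\,\gamma_{\ell(x)^2}(S(x,t)-y),\qquad
\Gamma^*_x=\sup_{|y|\le\ell(x)^{1.01}}\Gamma_x(y).
\]
For $x=-L$ take the supremum over twice this range. Given $x>-L$, put
$\ell=\ell(x)$ and $x'=\max(x-3\ell^2,-L)$. We claim that very likely
\be\label{rec}
\Gamma^*_x\le(1+\ell^{-0.05})\Gamma^*_{x'}+\ell^{-1}.
\ee

By the Markov property,
$\Gamma_x(y)=\sum_s\nu^L_{x'}(s)E^\w_{x',s}\gamma_{\ell^2}(S_x-y)$. Call $s$
\emph{near} if $|S(x',s)-y|\le\ell^{1.005}$. By \eqref{hmom}, very likely
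\be\label{far}
|S(x'',t)|\ge\tfrac12|t-\tau x''|\quad\text{for }x''\in\{x,x'\}
\text{ and all }t\text{ with }|t-\tau x''|\ge\ell^2 .
\ee
So the near $s$ satisfy $|s-\tau x'|\le\ell^2$. Apply Proposition
\ref{prop:crude} from each such starting point, to a fine polynomial grid of
translates of the Gaussian kernel. Very likely, for all $|y|\le\ell^{1.01}$ and
all near $s$,
\be\label{near}
\bigl|E^\w_{x',s}\gamma_{\ell^2}(S_x-y)-\gamma_{\ell(x')^2}(S(x',s)-y)\bigr|
\le\ell^{-1.099}.
\ee
The total $\nu^L_{x'}$-mass of the near $s$ is at most
$C\ell^{1.005}\Gamma^*_{x'}$, as one sees by covering the range of $S(x',s)$
with intervals of length $\ell$. So the near $s$ contribute at most
$(1+\ell^{-0.05})\Gamma^*_{x'}$.

A path from any other $s$ has $|S_x-S_{x'}|>\ell^{1.005}/2$ or
$|S_x-y|>\ell^{1.005}/2$. By \eqref{mtp} and \eqref{Vmom}, the part of
$\nu^L_x(t)$ carried by paths of the first kind has a negligible mean. For
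paths of the second kind the Gaussian factor is negligible. On the event
\eqref{far}, that factor also controls the sum over $|t-\tau x|\ge\ell^2$. So
on this event the contribution of all other $s$ is bounded, uniformly in $y$,
by a variable with a negligible mean. This proves \eqref{rec}.

At $x=-L$ we have $\nu^L_x\equiv1$. There \eqref{hmom} shows that $S(x,t)-t$
varies by $O_\prec(\ell^{1/2})$ over $|t-\tau x|\le\ell^2$, with
$\ell=\ell(-L)$. So $\Gamma_{-L}(y)=1+O_\prec(\ell^{-1/2})$ uniformly over the
range of $y$. Iterate \eqref{rec} from $x=0$, through the scales $2^j\ell_0$.
We obtain $\P(\Gamma_0^*>C)=O(\ell_0^{-\infty})$. Since
$\nu^L_0(0)\le C\ell_0\Gamma_0^*$ and $\ell_0$ is arbitrary, every moment of
$\nu_0^L(0)$ is bounded in $L$.

With these moment bounds, the same decomposition gives
$\|\Gamma_x(0)-\Gamma_{x'}(0)\|_p\le C_p\ell^{-0.09}$. Summing over scales,
$\|\Gamma_0(0)-1\|_p\le C_p\ell_0^{-0.09}$. By \eqref{hmom} we may replace
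$S(0,t)$ by $t$ in $\Gamma_0(0)$. Adding $m$ time shifts of the resulting
estimate yields
\[
\Bigl\|\sum_{t=1}^m(\nu^L_0(t)-1)\Bigr\|_p\le C_p(m\ell_0^{-0.09}+\ell_0).
\]
The choice $\ell_0=m^{0.92}$ gives \eqref{disc} for $\nu^L$. Also, by
\eqref{mtp} and \eqref{Vmom}, all but a negligible part of $\nu_0^L(0)$ is
carried by paths in the region \eqref{wedge} with $(x,t)=(0,0)$ and $c=1$. So
$\nu^L_0(0)$ is essentially $\cF(\ell^{0.51},0)$-measurable.

Finally, $\nu^L_0(0)$ is the $L$th iterate, applied to the constant $1$, of the
$L^1$ contraction
$g\mapsto\sum_sg\circ\theta_{-1,s}\,P^\w_{-1,s}(T_0=0)$. The iterates are
uniformly integrable. By the mean ergodic theorem their Ces\`aro averages
converge in $L^1$ to a fixed point $\nu$. It satisfies \eqref{nuinv} and
inherits the estimates above. Moreover
$\E[\nu_0^L(0)E^\w T_1]=E[T_{L+1}-T_L]\to\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inv}(b)]
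Sort the walks by their running maximum $y$ and the time $s$ at which they
reached it:
\be\label{fdef}
f(x,t)=v\sum_{y\ge x}\sum_{s\le t}\nu_y(s)\,P^\w_{y,s}(X_t=x,\ T_{y+1}>t).
\ee
Only terms with $y-x\le t-s$ contribute. By \eqref{B} the series converges in
every $L^p$. Its mean is $v\,\E[\nu E^\w T_1]=1$. Equation \eqref{finv} follows
from the Markov property, with \eqref{nuinv} accounting for the steps that
reach a new maximum.

Positivity and uniqueness follow by the argument of Kozlov \cite{Ko}. If
$g\ge0$ solves \eqref{finv}, then $g\ge\kappa\,g\circ\theta_{-1,-1}$. So
$\{g=0\}$ is invariant under $\theta_{1,1}$ up to null sets. This shift is
mixing, because $\mu\{|w(0)|\le k,\,|w(n)-n|\le k\}\to0$ for each $k$. Hence
$g>0$ a.s.\ or $g=0$ a.s. Let $f_1,f_2$ be two solutions with mean $1$. Then
$(f_1-f_2)^+$ is a subsolution, and the two sides of \eqref{finv} have equal
means, so it is a solution. It cannot be a.s.\ positive, and therefore
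$f_1=f_2$.
\end{proof}

\section{Convergence of the current fluctuations}\label{sec:cur}

\subsection{The quenched mean at one scale}
Call a test function \emph{localized} if, for some $|y_0|\le\ell^{1.001}$,
\[
|\partial_y^i\ph|\le C_i\ell^{-i}e^{-|y-y_0|/\ell}\qquad(i\ge1).
\]
For such $\ph$ and their translates define
\[
\cL(\ph)=\sum_s\nu_0(s)\bigl[E^\w_{0,s}\ph(m,S_m)-\ph(0,S(0,s))\bigr].
\]
Restrict the kernel of the double integral $\hat Q_k(t)$ to the trajectories in
$H_{k+1}\setminus H_k$. This is a negligible change, and we make it from now
on. Then $\hat Q_k$ is centered, $\cF_{k+1}$-measurable, and independent of
$\cF_k$. The variable $y_k=S(x_k,t_k)-t_k$ is $\cF_k$-measurable. So
\be\label{Edef}
\cE(\ph)=\tfrac12\tau''\sum_k\sum_t\ph'(x_k,t+y_k)\,\hat Q_k(t)
\ee
is a sum of exact martingale differences.

\begin{proposition}\label{prop:sharp}
For localized test functions, $\cL(\ph)-\cE(\ph)\prec\ell^{0.73}$ and
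$\|\cL(\ph)\|_p\le C_p\ell^{3/4}$.
\end{proposition}

\begin{proof}
The terms of $\cL(\ph)$ with $|s|>\ell^{1.005}$ have a negligible sum, by
localization, \eqref{hmom} and \eqref{Vmom}. Apply Lemma \ref{lm:exp} to the
other terms. By \eqref{nuinv} the weights $\nu_0(s)\beta_k(t)$ add up to
$\nu_{x_k}(t)$, up to a negligible error, when $|t-t_k|\le\ell^{1.003}$. For
the other $t$ the factor $\ph'$ is negligible. Thus
\[
\cL(\ph)=\sum_k\sum_t\nu_{x_k}(t)\,\ph'(x_k,S(x_k,t))\,G_k(t)
+O_\prec(\ell^{0.41}).
\]
By Proposition \ref{prop:nu}, $\nu_{x_k}(t)\prec1$, and it is essentially
$\cF_k$-measurable.

We reach $\cE(\ph)$ by four replacements. Each error is a sum to which
\eqref{burk} applies, with terms $O_\prec(\ell^{0.31})$. It remains to bound
the sum of the conditional variances. Suppose the covariance at lag $a$ is
$O_\prec(b\,c(a))$ and the coefficients are $O_\prec(\ell^{-1})$. Then this sum
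is $O_\prec(\ell^{1.01}\sum_{a\le2\ell^{1.01}}c(a))$.

(i) Drop $R_k$ from \eqref{Gsplit}. By Proposition \ref{prop:BG} we can take
$c(a)=1$ for $a<\ell^{0.4}$ and $c(a)=a^{-2/3}$ otherwise. The variance is
$O_\prec(\ell^{1.41})$.

(ii) Drop $\check Q_k$. By \eqref{Qcov} and localization, the variance is
$O_\prec(\ell^{3/2}d/b)=O_\prec(\ell^{1.45})$.

(iii) Replace $S(x_k,t)$ by $t+y_k$. By \eqref{hmom} the difference is
$O_\prec(\ell^{0.26})$. So the coefficients change by $O_\prec(\ell^{-1.74})$,
and the variance is $O_\prec(\ell)$.

(iv) Replace $\nu_{x_k}(t)$ by $1$. Pairs with $|t-t'|\le2\ell^{0.9}$
contribute $O_\prec(\ell^{1.01+0.45})$ to the variance. For the remaining
pairs, cut $\bT_k$ into intervals of length $\ell^{0.8}$, and consider two
intervals at distance at least $\ell^{0.9}$. On their product, the covariance
\eqref{Qasym} is constant up to a relative error $O(\ell^{-0.09})$. On each
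interval $\ph'$ varies by $O(\ell^{-1.2})$, and the average of $\nu_{x_k}-1$ is
$O_\prec(\ell^{-0.064})$ by \eqref{disc}. So these pairs contribute
$O_\prec(\ell^{1.515-0.064})$.

All four variances are $O_\prec(\ell^{1.46})$, which proves the first claim. By
\eqref{Qcov} and localization, the conditional variances in \eqref{Edef} sum to
at most $C\ell^{3/2}$, deterministically. So \eqref{burk} gives the second
claim.
\end{proof}

We need the bound for test functions with a random center that is not adapted.
Let $\ph$ be localized with $y_0=0$, and put
$\ph^\vartheta(x,y)=\ph(x,y-\vartheta\ell)$. If $\Theta$ is any random variable
whose moments are bounded uniformly in $\ell$, then
\be\label{random}
\|\cL(\ph^\Theta)\|_p\le C_p\ell^{3/4}.
\ee
Indeed, $\partial_\vartheta\ph^\vartheta$ is again a localized test function,
and
\be\label{sob}
\sup_{j\le\vartheta\le j+1}|\cL(\ph^\vartheta)|
\le|\cL(\ph^j)|+\int_j^{j+1}|\cL(\partial_\vartheta\ph^\vartheta)|\,d\vartheta .
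\ee
The $L^{2p}$ norm of the right side is $O(\ell^{3/4})$ if
$|j|+1\le\ell^{0.001}$. For all $j$ it is polynomially bounded in $\ell$ and
$j$, directly from the definition of $\cL$. Multiplying by
$P(j\le\Theta<j+1)^{1/2p}$ and summing over $j$ gives \eqref{random}.

\subsection{Summation over scales}
Define the mean arrival count $A(x,t)$ by $A(0,0)=0$ and
\begin{align*}
A(x,t)-A(x,t-1)&=\nu_x(t),\\
A(x,t)-A(x+1,t)&=\sum_{s\le t}\nu_x(s)P^\w_{x,s}(T_{x+1}>t).
\end{align*}
These two rules are consistent by \eqref{nuinv}. The mass that has reached $x$
by time $t$, but is then to the left of $x$, is
\[
A^-(x,t)=\sum_{y\ge x}\sum_{s\le t}\nu_y(s)P^\w_{y,s}(X_t<x,\ T_{y+1}>t).
\]
This is a stationary field with moments of all orders. By \eqref{fdef}, the
function $v(A-A^-)$ decreases by $f(x,t)$ from $(x,t)$ to $(x+1,t)$. Its
increment from $(x,t)$ to $(x,t+1)$ is the net flow of $f$ from $x-1$ to $x$.
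Consequently
\be\label{JA}
\lambda^{-1}E^\w J(x,t)=v\bigl(A(x,t)-A^-(x,t)+A^-(0,0)\bigr).
\ee
It remains to study the field $\cR=A-S$, which has stationary increments.

For $z=(x_*,t_*)$ and $x\le x_*$ put $\ph_z(x,y)=\Phi_{x_*-x+1}(S(z)-y)$ and
\[
A_z(x)=A(x,0)+\sum_t\nu_x(t)\bigl[\ph_z(x,S(x,t))-\ind\{t\le0\}\bigr].
\]
This interpolation has three properties.

First, $A_z(x_*)-A(z)$ is bounded in every $L^p$, by \eqref{hmom}.

Second, for $x'<x\le x_*$ the definitions and \eqref{nuinv} give
\be\label{piece}
A_z(x)-A_z(x')=\sum_s\nu_{x'}(s)
\bigl[E^\w_{x',s}\ph_z(x,S_x)-\ph_z(x',S(x',s))\bigr].
\ee
Move the origin to a point $z'$ at site $x'$. Then the right side is $\cL$
applied to a deterministic test function translated by $S(z)-S(z')$.

Third, write $o=(0,0)$. For fixed $z$,
\be\label{infty}
A_z(-m)-A_o(-m)\to S(z)\quad\text{in probability as }m\to\infty .
\ee
Indeed, the left side is $\sum_t\nu_{-m}(t)g(S(-m,t))$ with
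$g=(\ph_z-\ph_o)(-m,\cdot)$. The function $g$ has integral $S(z)$, has size
$O(m^{-1/2})$, and varies and decays on the scale $\sqrt m$. By \eqref{hmom} we
may replace $S(-m,t)$ by $t$ plus a random constant. Then \eqref{disc} and
summation by parts replace $\nu_{-m}$ by $1$.

\begin{lemma}\label{lm:scales}
Let $0\le x_*\le Cn$ and $|t_*-\tau x_*|\le C\sqrt n$. Then
$\|\cR(z)\|_p\le C_pn^{3/8}$. For $1\le M\le n$, the variable
$\cR_M(z)=A_z(x_*-\fl{n/M})-A_z(-Mn)$ satisfies
\be\label{trunc}
\|\cR(z)-\cR_M(z)+\cR_M(o)\|_p\le C_p\,n^{3/8}M^{-1/8}.
\ee
\end{lemma}

\begin{proof}
Cut $[-n,x_*]$ into pieces on which $x_*-x+1$ is of order $\ell^2$, with
$\ell=1,2,4,\dotsc$. For a piece $[x',x]$ take
$z'=(x',t_*-\fl{\tau(x_*-x')})$. By \eqref{hmom}, $(S(z)-S(z'))/\ell$ has
bounded moments. So \eqref{random} bounds \eqref{piece} by $C_p\ell^{3/4}$ in
$L^p$. The same applies to $o$.

To the left of $-n$, use pieces on which $|x|$ is of order $\ell^2$, with
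$\ell=2^j\sqrt n$, and take $z'=(x',\fl{\tau x'})$. Treat $z$ and $o$ together
by writing
\[
\ph_z-\ph_o=\int_0^1\Bigl[S(z)\,\gamma_{ax_*-x+1}
+\tfrac12\sigma^2x_*\,\gamma'_{ax_*-x+1}\Bigr](aS(z)-y)\,da .
\]
The two integrands are random translates of localized test functions,
multiplied by $S(z)/\ell$ and by $x_*/\ell^2$. Both factors are
$O(\sqrt n/\ell)$ in every $L^p$. By \eqref{random} and H\"older's inequality,
such a piece contributes $O(\sqrt n\,\ell^{-1/4})$ to $A_z-A_o$.

By the first property and \eqref{infty}, $\cR(z)$ is the sum of all these
contributions, up to a term bounded in $L^p$. The two geometric series sum to
$O(n^{3/8})$. The parts omitted in \eqref{trunc} are those with
$\ell\le C\sqrt{n/M}$ or $\ell\ge c\sqrt{Mn}$. They sum to
$O(n^{3/8}M^{-3/8})$ and $O(n^{3/8}M^{-1/8})$.
\end{proof}

\subsection{Identification of the limit}
Let
\be\label{alpha}
\alpha=\Bigl(\frac{\tau''}2\Bigr)^2\frac{2\rho^2}{\sqrt{4\pi q}}
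=\frac{\rho^2(\tau'')^2}{4\sqrt{\pi q}} .
\ee
Let $\Xi$ be a Gaussian noise on $\R^2$ with covariance
$\alpha\,\delta(x-x')|y-y'|^{-1/2}$. For $x\ge0$ put
\[
\cZ_M(x,y)=\int_{-M}^{x-1/M}\!\!\int_\R\gamma_{x-x'}(y-y')\,\Xi(dx',dy'),
\qquad \cZ(x,y)=\lim_{M\to\infty}\bigl(\cZ_M(x,y)-\cZ_M(0,0)\bigr).
\]
To compute the variance of this $L^2$ limit, let
$k(x,y)=\mE|y+\sigma\sqrt x\,\zeta|^{-1/2}$ and
$\bar k(x,y)=\mE|y+\sigma\sqrt x\,\zeta|^{3/2}$. Then
$\partial_x\bar k=\frac38\sigma^2k$, and
\be\label{calZ}
\begin{aligned}
\mE\cZ(x,y)^2&=\alpha\int_0^xk(2a,0)\,da
+\alpha\int_0^\infty\bigl[k(2a+2x,0)+k(2a,0)-2k(2a+x,y)\bigr]\,da\\
&=\frac{8\alpha}{3\sigma^2}\,\bar k(x,y).
\end{aligned}
\ee
The process $\cZ$ has stationary increments. By \eqref{Dsig}, \eqref{alpha} and
\eqref{calZ}, $Z(s,r)=v\cZ(vs,-\tau r)$ satisfies \eqref{Zcov} with the
constant \eqref{K}.

\begin{proposition}\label{prop:fdd}
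Let $\tilde B$ be a two-sided Brownian motion with variance $\rho$ per unit
time, independent of $\Xi$. Take finitely many points $z_i=(x^{(i)},t^{(i)})$
with $x^{(i)}/n\to\bar x_i\ge0$ and
$(t^{(i)}-\tau x^{(i)})/\sqrt n\to\bar t_i$. Then, jointly,
\[
n^{-1/2}h(\fl{n\,\cdot},0)\Rightarrow\tilde B,\qquad
n^{-3/8}\cR(z_i)\Rightarrow\cZ\bigl(\bar x_i,\ \bar t_i-\tau'\tilde B(\bar x_i)\bigr).
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lm:scales} and stationarity of increments, we may move a point
with $x^{(i)}<0$ along the direction $(1,\tau)$ to site $0$. So assume
$x^{(i)}\ge0$. Include $o$ among the points. Fix $M$, let $\ell=\sqrt n$, and
start the block construction from $z'=(-Mn,\fl{-\tau Mn})$.

Let $\ph_{i,y}$ be the test function that represents $\cR_M(z_i)$ in
\eqref{piece}, with the random translation $S(z_i)-S(z')$ replaced by a
deterministic $y\ell$. By \eqref{Qcov}, \eqref{Qasym} and Riemann summation,
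the conditional covariances of the martingales $\ell^{-3/4}\cE(\ph_{i,y})$
converge in probability to the covariances of $\cZ_M(\bar x_i,y)$. The shifts
$y_k$ do not affect this limit, because \eqref{Qasym} depends only on $t-t'$.

Consider also the martingale with increments
\[
\ell^{-1}\bigl(\w(H_{k+1}\setminus H_k)-\rho\,\mu(H_{k+1}\setminus H_k)\bigr).
\]
By \eqref{hmom} it differs by $O_\prec(\ell^{-1/2})$ from the corresponding
increments of $\ell^{-1}h(\cdot,0)$. Its increments are in the first chaos and
the $\hat Q_k$ are in the second, so the mixed conditional covariances vanish.
The increments of all these martingales are $O_\prec(\ell^{-0.4})$, which gives
the Lindeberg condition. The martingale central limit theorem and Proposition
\ref{prop:sharp} show that $\ell^{-3/4}\cL(\ph_{i,y})$ and
$\ell^{-1}h(\fl{n\,\cdot},0)$ converge jointly to the independent processes
$\cZ_M(\bar x_i,y)$ and $\tilde B$.

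By Proposition \ref{prop:sharp}, $\ell^{-3/4}\partial_y\cL(\ph_{i,y})$ is
bounded in every $L^p$. So the convergence is locally uniform in $y$. We may
therefore substitute
\[
y=\frac{S(z_i)-S(z')}\ell\ \Rightarrow\
\bar t_i-\tau'\tilde B(\bar x_i)+\tau'\tilde B(-M).
\]
The last term is common to all $i$ and independent of $\cZ_M$, whose law is
invariant under shifts of $y$. So it can be dropped without changing the joint
law. Finally let $M\to\infty$ and use \eqref{trunc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(x,t)=(\fl{nvs+r\sqrt n},\fl{ns})$ with $(s,r)$ in a compact set, and take
$\ell=\sqrt n$. Given $\w$, $J(x,t)$ is the difference of two independent
Poisson variables. By \eqref{Vmom} and the moment bounds for $f$, their means
are $O(\sqrt n)$ in every $L^p$. So $J-E^\w J\prec n^{1/4}$. By \eqref{S} and
\eqref{hmom},
\[
vS(x,t)=vt-x+\frac{v'}vh(x,t)=\sqrt n\,(B_n(s)-r)+O_\prec(n^{1/4}).
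\]
Together with \eqref{JA}, this gives
\[
Z_n(s,r)=v\,n^{-3/8}\cR(x,t)+O_\prec(n^{-1/8}),
\]
uniformly on the compact set. The same holds with $E^\w J$ in place of $J$.

In Proposition \ref{prop:fdd} we have $\bar x=vs$ and $\bar t=-\tau r$. With
$B(s)=(v'/v)\tilde B(vs)$ we have $-\tau'\tilde B(vs)=\tau B(s)$. So the
finite-dimensional distributions of $Z_n$ converge, jointly with $B_n$, to
those of $v\cZ(vs,\tau(B(s)-r))=Z(s,r-B(s))$. By Lemma \ref{lm:scales} and
stationarity of increments,
\[
\|\cR(x,t)-\cR(x',t')\|_p\le
C_p\bigl(|x-x'|^{3/8}+|t-t'-\tau(x-x')|^{3/4}\bigr)
\]
for every $p$. Kolmogorov's criterion gives tightness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:var}]
By \eqref{JA} and \eqref{hmom},
$\sum_{0\le x<L}f(x,0)-L=-v\cR(L,0)+O(\sqrt L)$ in $L^2$. Apply Proposition
\ref{prop:fdd} and Lemma \ref{lm:scales} with $n=L^2$. They show that
$vL^{-3/4}\cR(L,0)$ converges to $Z(0,1)$ in distribution and is bounded in
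$L^4$. So its second moment converges to $K$. The conditional Poisson
fluctuations add only $\lambda L$ to the variance of $\sum\eta_0(x)$.
\end{proof}

\section{Positivity of the limiting variance}\label{sec:K}

\begin{proof}[Proof of Theorem \ref{thm:K}]
By \eqref{finv}, the measure $f\,d\P$ is invariant for the environment seen
from the walk. Hence
\be\label{vf}
v=\E\bigl[f\cdot(2\pi(N(0,0))-1)\bigr].
\ee

(b) Since $f>0$, \eqref{vf} gives $v<2p_\bullet-1$. The result quoted after
\eqref{std} shows that $v\to2p_\bullet-1$ as $\rho\to\infty$. So $\tau$ is not
affine on any half-line. As $\tau''$ is continuous, the claim follows.

(a) Choose $u$ with $0<2u<2\inf\pi-1$. We first show that the regeneration time
has an exponential tail, uniformly for $\rho$ in a bounded interval
$[0,\rho_1]$.

Let $\hat X$ be the biased walk that steps right exactly when $U_t\le\inf\pi$.
Let $s_1<s_2<\dotsb$ be the times that satisfy (R1) and (R2) for $\hat X$, and
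let $s_0=0$. These are the classical regeneration times of a biased walk. The
pieces of $\hat X$ between them are i.i.d., and their lengths, like $s_1$, have
exponential tails. The increments of $X$ dominate those of $\hat X$, so
$z_j=(X_{s_j},s_j)$ satisfies (R1) and (R2) for $X$. Also
$\chi(z_j)-\chi(z_{j-1})$ is at least the corresponding increment
$\hat\chi_j>0$ for $\hat X$.

Condition on $(U_t)$ and reveal successively the trajectories in $W^-_{z_j}$,
$j\ge1$. Let $M_j$ be the maximum of $\chi(w(t),t)-\chi(z_j)$ over $t\ge s_j$
and over the trajectories first revealed at step $j$. Use \eqref{cone} and a
union bound over the possible positions of $z_j$. Given the earlier steps,
$M_j\ge k$ has probability at most $C(s_j-s_{j-1}+1)e^{-ck}$. If
$s_j-s_{j-1}=1$, then $z_j$ is known in advance, and $M_j<0$ has probability at
least $c$.

We can therefore construct $\hat M_j\in\Z_+$ with $M_j<\hat M_j$, such that the
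triples $(s_j-s_{j-1},\hat\chi_j,\hat M_j)$ are independent, have exponential
tails, and are identically distributed for $j\ge2$. Such a triple equals
$(1,1-u,0)$ with probability at least $c$. Define a Markov chain by $Y_0=0$ and
$Y_j=\max(Y_{j-1}-\hat\chi_j,\hat M_j)$. If $Y_j=0$ with $j\ge1$, then (R3)
holds at $z_j$. For small $\e$,
\[
E[e^{\e Y_j}|Y_{j-1}]\le e^{\e Y_{j-1}}Ee^{-\e\hat\chi_j}+Ee^{\e\hat M_j},
\qquad Ee^{-\e\hat\chi_j}<1 .
\]
From any bounded set the chain reaches $0$ in a bounded number of steps with
probability bounded below. So its hitting time of $0$ has an exponential tail,
and the same is true of the first regeneration time.

The renewal theorem now shows that the functions $\tau_y$ of Lemma
\ref{lm:smooth} satisfy $|\tau_{y+1}-\tau_y|\le Ce^{-cy}$ on $[0,\rho_1]$. Each
$\tau_y$ is the mean of a function bounded by $y/u$ of a Poisson process of
mass $O(y)\rho$. So it is entire in $\rho$, and it is at most $e^{Cy}$ on a
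bounded complex neighborhood of $[0,\rho_1]$. The function
$\log|\tau_{y+1}-\tau_y|$ is subharmonic, and the harmonic measure of
$[0,\rho_1]$ tends to $1$ near each interior point of this interval. Hence
$\sum(\tau_{y+1}-\tau_y)$ converges uniformly in a complex neighborhood of each
such point. So $\tau$ is analytic on $(0,\infty)$, and it is continuous at $0$
with $v(0)=2\pi(0)-1$.

If $\pi$ is monotone and not constant, then \eqref{vf} and $f>0$ give
$v(\rho)\ne v(0)$ for $\rho>0$. So $\tau$ is bounded and not constant on
$(0,\infty)$, and therefore not affine. The zeros of the analytic function
$\tau''$ are then isolated.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BRS} M.~Bal\'azs, F.~Rassoul-Agha and T.~Sepp\"al\"ainen. The random
average process and random walk in a space-time random environment in one
dimension. \emph{Comm. Math. Phys.} 266 (2006).

\bibitem{BCR} N.~Berger, M.~Cohen and R.~Rosenthal. Local limit theorem and
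equivalence of dynamic and static points of view for certain ballistic random
walks in i.i.d.\ environments. \emph{Ann. Probab.} 44 (2016).

\bibitem{BS} E.~Bolthausen and A.-S.~Sznitman. On the static and dynamic points
of view for certain random walks in random environment. \emph{Methods Appl.
Anal.} 9 (2002).

\bibitem{Bu} D.~L.~Burkholder. Distribution function inequalities for
martingales. \emph{Ann. Probab.} 1 (1973).

\bibitem{CKR} G.~Conchon-Kerjan, D.~Kious and P.-F.~Rodriguez. Sharp threshold
for the ballisticity of the random walk on the exclusion process.
arXiv:2409.02096.

\bibitem{DBBR} D.~Das, A.~Basu, M.~Barma and S.~Ramaswamy. Weak and strong
dynamic scaling in a one-dimensional driven coupled-field model: effects of
kinematic waves. \emph{Phys. Rev. E} 64 (2001).

\bibitem{EK} D.~Erta\c{s} and M.~Kardar. Dynamic roughening of directed lines.
\emph{Phys. Rev. Lett.} 69 (1992).

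\bibitem{GJ} P.~Gon\c{c}alves and M.~Jara. Nonlinear fluctuations of weakly
asymmetric interacting particle systems. \emph{Arch. Ration. Mech. Anal.} 212
(2014).

\bibitem{HHSST} M.~Hil\'ario, F.~den Hollander, R.~S.~dos Santos,
V.~Sidoravicius and A.~Teixeira. Random walk on random walks. \emph{Electron.
J. Probab.} 20 (2015). arXiv:1401.4498.

\bibitem{HKT} M.~Hil\'ario, D.~Kious and A.~Teixeira. Random walk on the simple
symmetric exclusion process. \emph{Comm. Math. Phys.} 379 (2020).

\bibitem{HS} F.~Huveneers and F.~Simenhaus. Random walk driven by the simple
exclusion process. \emph{Electron. J. Probab.} 20 (2015).

\bibitem{JM} M.~Jara and O.~Menezes. Symmetric exclusion as a random
environment: invariance principle. \emph{Ann. Probab.} 48 (2020).

\bibitem{JRS} M.~Joseph, F.~Rassoul-Agha and T.~Sepp\"al\"ainen. Independent
particles in a dynamical random environment. arXiv:1110.1889.

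\bibitem{Ko} S.~M.~Kozlov. The method of averaging and walks in inhomogeneous
environments. \emph{Russian Math. Surveys} 40 (1985).

\bibitem{Ku} R.~Kumar. Space-time current process for independent random walks
in one dimension. \emph{ALEA} 4 (2008).

\bibitem{LP} G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}.
Cambridge University Press, 2017.

\bibitem{LL} G.~F.~Lawler and V.~Limic. \emph{Random Walk: A Modern
Introduction}. Cambridge University Press, 2010.

\bibitem{Li} T.~Lindvall. \emph{Lectures on the Coupling Method}. Wiley, 1992.

\bibitem{PS} J.~Peterson and T.~Sepp\"al\"ainen. Current fluctuations of a
system of one-dimensional random walks in random environment. \emph{Ann.
Probab.} 38 (2010).

\bibitem{Se} T.~Sepp\"al\"ainen. Second-order fluctuations and current across
characteristic for a one-dimensional growth model of independent random walks.
\emph{Ann. Probab.} 33 (2005).

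\bibitem{Sp} H.~Spohn. Nonlinear fluctuating hydrodynamics for anharmonic
chains. \emph{J. Stat. Phys.} 154 (2014).

\end{thebibliography}
\end{document}
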